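\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\def\eps{\varepsilon}
\def\K{\mathbb{K}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Subconvexity with one bounded parameter]{Subconvexity for $\GL_n$ with one bounded parameter and effective QUE over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

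\begin{abstract}
We prove a subconvex bound for $L$-functions on $\GL_n\times\GL_{n+1}$, for every $n\geq3$ and over every number field, when the second factor is fixed and all but one of the archimedean parameters of the first grow. This conductor-dropping case contains the even symmetric powers of modular forms. We deduce quantum unique ergodicity (QUE) and decorrelation with a polynomial rate, including for Bianchi forms and on compact quotients.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $\varphi$ lie in a cuspidal representation $\pi$ of $\GL_2$. By the triple product formula \cite{Wat,Ich}, the rate at which $|\varphi|^2$ equidistributes is governed by
\begin{equation}\label{eq:triple}
L(\tfrac12,\pi\times\tilde\pi\times\sigma)=L(\tfrac12,\sigma)\,L(\tfrac12,\ad\pi\times\sigma).
\end{equation}
Nelson \cite{Soft} bounded the local factors in that formula uniformly. Over any number field, a polynomial rate therefore follows from a subconvex bound for \eqref{eq:triple} in $\pi$, with polynomial dependence on $\sigma$.

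The obstacle is that $\ad\pi$ has archimedean parameters $(\nu,0,-\nu)$. Every self-dual representation of odd rank has such a vanishing parameter. The spectral bounds of Blomer--Buttcane for $\GL_3$ \cite{BB} and of Nelson for $\GL_n$ \cite{Std} require all parameters to grow. For symmetric squares there are the hybrid bounds of Khan--Young \cite{KY}, and in general there is the logarithmic saving of Soundararajan--Thorner \cite{ST}. QUE on the modular surface was proved without subconvexity \cite{Lin,Sou,HS}. Logarithmic rates for Maass forms were recently obtained by Huang, Thorner and Zenz (see \cite{Hua,Zen}).

We obtain a power saving in the presence of one bounded parameter, in every rank $n\ge3$ and over every number field.

\subsection{Notation and setup}
Fix a number field $F$ of degree $d$, with ring of integers $\cO$, and fix $n\geq3$. We write $L(\dotsb)$ for the finite part of an $L$-function and $C(\dotsb)$ for the analytic conductor. By an \emph{isobaric} representation we mean an isobaric sum of unitary cuspidal ones.

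Let $\Pi$ be a unitary cuspidal representation of $\GL_n$ over $F$. At each embedding $F\to\mathbb C$, its infinitesimal character is a multiset $\{\nu_1,\dots,\nu_n\}$. For $T,Q\geq1$, we say that $\Pi$ has \emph{type} $(T,Q)$ if its conductor has norm at most $Q$ and, at every embedding and after reordering,
\[
T/Q\leq|\nu_j|\leq TQ\quad(j<n),\qquad|\nu_n|\leq Q .
\]
We use the same term for $\ad\pi$ when $\pi$ is dihedral.

\subsection{Subconvex bounds}
\begin{theorem}\label{thm:main}
There are $\delta_0,A>0$, depending only on $n$ and $F$, such that for all $\Pi$ of type $(T,Q)$ and all isobaric $\Sigma$ on $\GL_{n+1}$,
\[
L(\tfrac12,\Pi\times\Sigma)\ll_{n,F}T^{d(n^2-1)/4-\delta_0}\,(Q\,C(\Sigma))^{A}.
\]
\end{theorem}

The convexity exponent is $d(n^2-1)/4$. Below, $\delta_0$ and $A$ may change from one statement to the next.

\begin{corollary}\label{cor:sub}
\begin{enumerate}[(a)]
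\item For $\Pi$ of type $(T,Q)$, we have $L(\frac12,\Pi)\ll T^{d(n-1)/4-\delta_0}Q^A$.
\item Fix $j\geq1$. For a holomorphic Hecke eigencuspform $f$ of level one and weight $k$, we have $L(\frac12,\operatorname{sym}^{2j}f)\ll k^{j/2-\delta_0}$.
\item If $\pi$ is cuspidal on $\GL_2$, $\ad\pi$ has type $(T,Q)$, and $\sigma$ is isobaric on $\GL_2$, then $L(\frac12,\ad\pi\times\sigma)\ll T^{d-\delta_0}(Q\,C(\sigma))^A$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), take $\Sigma=1\boxplus\dots\boxplus1$. Part (b) follows from (a) and \cite{NT}. For (c), take $\Pi=\ad\pi$ \cite{GJ} and $\Sigma=\sigma\boxplus\sigma$. If $\pi$ is dihedral, the $L$-function factors and \cite{MV} applies instead.
\end{proof}

The odd symmetric powers are covered by \cite{Std}. Thus (b) completes the weight aspect for all symmetric powers.

\begin{remark}
The saving is very small, and we do not compute it. We assume that the archimedean places grow at comparable rates, and we obtain no saving in the level aspect.
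\end{remark}

\subsection{Effective quantum unique ergodicity}
Let $D$ be a quaternion algebra over $F$, possibly split, and let $[D]$ be the adelic quotient of $D^\times/F^\times$.

\begin{theorem}\label{thm:que}
Fix $Q$, a level, and $\Psi\in C_c^\infty([D])$ orthogonal to the one-dimensional representations. Let $\varphi_1,\varphi_2$ be unit vectors of that level in infinite-dimensional cuspidal representations $\pi_1,\pi_2$, equal or not. If $\ad\pi_1$ has type $(T,Q)$, then
\[
\langle\Psi\varphi_1,\varphi_2\rangle\ll T^{-\delta_0}.
\]
\end{theorem}
\begin{proof}
Suppose first that $\pi_1=\pi_2$. Expand $\Psi$ spectrally and apply Ichino's formula and its Eisenstein analogue, as in \cite[Theorem 6]{Soft}. The archimedean local factors have product $O(T^{-d})$, with polynomial dependence on the observable. This is \cite[Theorem 1]{Soft} at split places and Schur orthogonality at the others. Corollary \ref{cor:sub}(c) and the lower bound for adjoint $L$-values at $1$ give the estimate $T^{-\delta_0}\mathcal S(\Psi)$, where $\mathcal S$ is an adelic Sobolev norm as in \cite[\S2]{MV}. The local bound of \cite{Soft} is uniform in the vectors, so we may also translate $\varphi_2$ at one or two further primes.

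In general, we amplify as in \cite[\S4]{Ven} and \cite[\S5.2]{MV} (compare \cite{HMN}). Apply the usual amplifier of length $L$ for $\pi_2$ to $\Psi\varphi_1$, and expand the square of its norm. The terms are multiples of $\langle\Psi\,\overline{t\Psi}\,\varphi_1,t\varphi_1\rangle$, with $t$ a Hecke translation. The one-dimensional constituents of $\Psi\,\overline{t\Psi}$ contribute products of two decaying matrix coefficients. The first paragraph bounds the rest. Hence $|\langle\Psi\varphi_1,\varphi_2\rangle|^2\ll L^{-c}+L^{O(1)}T^{-\delta_0}$ for some $c>0$. Take $L$ to be a small power of $T$.
\end{proof}

\begin{example}
The theorem applies to Hecke--Maass forms on congruence hyperbolic $3$-manifolds defined over imaginary quadratic fields, compact or not, and to Hilbert modular forms of large parallel weight. For $F=\mathbb Q$, it applies to Maass and holomorphic forms on modular and Shimura curves, and to Hecke eigenfunctions on the sphere. It also gives polynomial decay of correlations between distinct eigenforms.
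\end{example}

\subsection{Reduction of the proof}
We argue by contradiction in the Kirillov model of $\GL_{n+1}$, treated semiclassically. This viewpoint comes from Nelson--Venkatesh \cite{NV} and \cite{Std}. Our use of automorphic functionals follows Bernstein--Reznikov \cite{BR}.

A large $L$-value produces two correlated vectors $a$ and $b$ (\S\ref{sec:vectors}). The vector $b$ is invariant under a congruence group. The vector $a$ is invariant under a lattice of Fourier integral operators, and its mass is uniform along a unipotent subgroup. In \S\ref{sec:reduction}, we deduce that a certain average of long words in these symmetries cannot be small.

Because one parameter is bounded, the Fourier integral operators preserve the kernel of each nilpotent matrix in phase space. As a result, the derivatives of our words do not grow with their length, although the words become very numerous (\S\ref{sec:words}). In \S\ref{sec:bounds}, we find a scale at which many words nearly coincide but few coincide more closely. The quotient of two such words is an oscillating pseudodifferential operator. Uniformity of mass then shows that the average is small after all.

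\section{Preliminaries}
From now on, $C$ and $c$ denote large and small positive constants, depending only on $n$ and $F$ unless we indicate otherwise. Put $\K:=F\otimes\mathbb R$, with the maximum norm. We write $\Tr$ for the trace down to $\mathbb R$, and $e(x):=e^{2\pi ix}$.

\subsection{The contrary hypothesis}\label{sec:contrary}
Set
\[
y:=T^{(n-1)/n},\qquad h:=1/(2\pi y),\qquad N:=y^{dn(n+1)/2}=T^{d(n^2-1)/2}.
\]
Suppose that Theorem \ref{thm:main} fails. By the convexity bound, there is a sequence along which $T\to\infty$, $Q\,C(\Sigma)=T^{o(1)}$ and $|L(\frac12,\Pi\times\tilde\Sigma)|\geq N^{1/2-o(1)}$.

By \cite{Li} and a contour shift, the coefficients of $L(s,\Pi\times\tilde\Pi)$ up to $x$ have sum at most $T^{o(1)}x$, for all $x$. For $x\le T^{O(1)}$, the same holds for $\Sigma\times\tilde\Sigma$, and in absolute value for $\Pi\times\tilde\Sigma$. The approximate functional equation thus gives a smooth sum of length $N^{1+o(1)}$ with no power saving.

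Let $S$ be the set of primes at which $F$, $\Pi$ or $\Sigma$ ramifies, and write $L^S(s,\Pi\times\tilde\Sigma)=\sum_r\lambda(r)r^{-s}$. The omitted Euler factors converge absolutely on $\Re s=1-c$ \cite{MS}, with sum $T^{o(1)}$. Removing them, we find a smooth function $V$ with
\begin{equation}\label{eq:large}
\Bigl|\sum_r\frac{\lambda(r)}rV(N/r)\Bigr|\geq T^{-o(1)},
\end{equation}
such that $V$, $V'$ and $x^{\pm1}$, for $x\in\supp V$, are bounded by $T^{o(1)}$.

Let $K_0=T^{o(1)}$ tend to infinity and bound all of these losses. Choose $K=T^{o(1)}$ with $K_0=K^{o(1)}$. We write $X\lessapprox X'$ for $|X|\leq K^{o(1)}|X'|$.

\subsection{Phase space}\label{sec:phase}
Let $G:=\GL_{n+1}(\K)$ act on row vectors. Let $v:=(0,\dots,0,1)$, with stabilizer $P=U\rtimes\GL_n(\K)$, where $U\cong\K^n$. Let $J$ be the lower triangular nilpotent Jordan block. The map $z\mapsto\tau=zJz^{-1}$ identifies $P$ with the set of nilpotent matrices for which $v$ is cyclic. The \emph{coordinates} of a vector $u$ at $\tau$ are given by $u=\sum_{j=0}^nu_jv\tau^j$. We view them as an element of $\K[X]/X^{n+1}$.

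We use two kinds of maps. First, $g\in G$ acts by $\tau\mapsto g\tau g^{-1}$ wherever $vg$ is cyclic. If $z'$ is the image of $z$, and $w$ denotes the coordinates of $vg$ at $z$, then
\begin{equation}\label{eq:cocycle}
gz=z'\,w(J)\quad\text{in }G .
\end{equation}

Second, fix $\xi_1,\dots,\xi_{n-2}=O(T^{-c})$ in $\K$, to be determined in Lemma \ref{lem:kir}. Define the covector $\xi=\xi_\tau$ by $\xi(u):=u_{n-1}+\sum_{j=1}^{n-2}\xi_ju_j$. For $f\in\K^{n+1}/\K v=\K^n$, let $\kappa_f\tau$ be the nilpotent matrix $\tau'$ with
\[
u\tau'\equiv u\tau-\xi(u)f\pmod{\K v}.
\]
The covector $\xi$ is characterized by $\xi(v)=0$ and by the determinant of $X-\tau$ with its last column replaced by $\xi$. Column operations show that $\xi_{\tau'}=\xi_\tau$. Thus $\kappa$ is a birational action of $\K^n$. It commutes with $U$ and preserves both $\xi$ and $\eta:=v\tau\bmod\K v$.

Since $\xi(v\tau^n)=0$, the construction can be carried out modulo the kernel of $\tau$. Hence
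\begin{equation}\label{eq:fiber}
\kappa_f\tau=\tau+E(\tau),
\end{equation}
where $E(\tau)$ kills $\ker\tau$ and depends only on that line and on the map induced by $\tau$ on the quotient.

If the $\xi_j$ vanish, then induction on $j$ gives
\begin{equation}\label{eq:frame}
v\tau'^j=v(\tau^j+f_{n-1}\tau^{j-1}+\dots+f_{n-j})\quad(j<n),\qquad v\tau'^n=(1-f_n)v\tau^n .
\end{equation}
In that case $uE(\tau)$ is a combination of $v$ and $f$, whose coefficients are linear in $u_0,\dots,u_{n-1}$ and polynomial in $f_0,\dots,f_{n-1}$. In general, these formulas hold up to $O(T^{-c}Y^C)$ for data of size $Y\le T^c$.

\subsection{Kirillov models}
Let $\cH$ be the representation of $P$ unitarily induced from the standard generic character. By \cite{Bar}, restriction of Whittaker functions identifies $\Sigma_\infty$ with $\cH$. We also have $\cH=L^2(\K^n;\Pi_\infty)$. Here $U$ acts by characters, $\GL_n(\K)$ acts diagonally, and $\Phi$ corresponds to $g\mapsto|\det g|^{1/2}W_{\Phi(e_ng)}(g)$.

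Translate functions in $\cH$ on the left by $\operatorname{diag}(y^n,\dots,y)$. Using the Iwasawa decomposition, view them as functions on $M:=N_n\backslash\GL_n(\K)$, where $N_n$ is the upper unipotent group. We take $h$ as Planck's constant. The moment map then identifies $T^*M$ with the phase space $P$. Elements of $C_c^\infty(M)$ are smooth vectors of $\Sigma_\infty$ \cite[Proposition 5]{Jac}, and likewise lie in the Schwartz space $\mathcal S(\K^n;\Pi_\infty)$.

\begin{lemma}\label{lem:kir}
For $X\in\mathfrak g$, the operator $\frac hi\Sigma_\infty(X)$ is a semiclassical differential operator on $M$ with symbol $\Tr(X\tau)+O(hK_0^C)$. There are $\xi_j$ as above and $\epsilon\in\K^\times$, with $\epsilon^{\pm1}\lessapprox1$, such that the following holds. If $\cV_f$ denotes translation by $f/\epsilon$ on $L^2(\K^n;\Pi_\infty)$, then $\frac hi\frac d{dt}\cV_{tf}|_{t=0}$ is such an operator, with symbol $-\Tr\xi_\tau(f)+O(hK_0^C)$. The two Hamiltonian flows are conjugation by $\exp(tX)$ and $\kappa_{tf}$.
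\end{lemma}
\begin{proof}
We treat a real place. At a complex place, treat the holomorphic and antiholomorphic generators separately.

Put $\hat E_{ij}:=\frac hiE_{ij}$. On a Whittaker model of $\GL_k$, the $l$th coefficient of the Capelli determinant acts by the $l$th elementary symmetric function $c_l$ of the parameters. Each of its monomials has at most one factor from the last row. Order the factors with the upper nilpotent ones first, then the last row, then the lower triangular subalgebra $\mathfrak b$ of $\mathfrak{gl}_{k-1}$.

On evaluation at the identity, each $\hat E_{j,j+1}$ becomes $1$ and the other upper nilpotent generators become $0$. The $l$th coefficient has degree $l$ and weight zero. It therefore involves $\hat E_{kj}$ only for $j\geq k+1-l$, and $\hat E_{k,k+1-l}$ occurs with coefficient $\pm1$. Solving this triangular system gives
\[
(\hat E_{kj}W)(1)=\sum_{l=0}^k(h/i)^lc_l\,(\mathcal D_{jl}W)(1),
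\]
where the $\mathcal D_{jl}$ are universal polynomials in $h$ and $\frac hi\mathfrak b$. Conjugation gives the formula at other points, with polynomially bounded coefficients. The principal symbols solve the commutative version of the system, which prescribes a characteristic polynomial. Taking $k=n+1$ proves the first assertion.

In the second model, with variable $p\in\K^n$, we have $E_{ij}=E^\Pi_{ij}+p_i\partial_j+\frac12\delta_{ij}$. The identity of $M$ corresponds to $p=ye_n$. There,
\[
\tfrac hi\partial_j=y^{-1}\bigl(\hat E_{nj}-\hat E_{nj}^\Pi+O(h)\bigr).
\]
Apply the formula with $k=n$. Up to powers of $Q$, the quantity $h^lc_l/y$ has size $1$ for $l=n-1$, is at most $T^{-1/n}$ for $l<n-1$, and is at most $h$ for $l=0$ and $l=n$. This gives $\epsilon$ and $\xi$, by the characterization of $\xi$ in \S\ref{sec:phase}. The flows are read off from the commutation relations.
\end{proof}

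\subsection{Operator calculus}
Let $K_0\le Y\leq T^c$ and $P_Y:=\{z:\|z^{\pm1}\|\leq Y\}$. A \emph{$Y$-symbol} is a smooth function $\phi$, supported in $P_Y$, with $\partial^\alpha\phi\ll_\alpha Y^{1+|\alpha|}$. We use the standard calculus \cite[Chapters 4 and 14]{Zwo}, with compactly supported kernels. Thus $\Op(\phi)^*=\Op(\bar\phi)$ and
\[
\Op(\phi)\Op(\phi')=\Op(\phi\phi')+O(hY^C),\qquad\|\Op(\phi)\|\ll\sup|\phi|+h^{1/2}Y^C.
\]
We use one letter for a unitary operator and for its classical map.

\begin{lemma}\label{lem:egorov}
Let $\gamma$ be an element of $G$, or an operator $\cV_f$, of size at most $Y$. Let $\phi$ be a $Y$-symbol with $\gamma(\supp\phi)\subset P_Y$. In the second case, assume that $|f_n|\leq1/2$ on $\supp\phi$. Then
\[
\gamma\Op(\phi)\gamma^{-1}=\Op(\phi\circ\gamma^{-1}+h\phi')+O(h^\infty)
\]
for a $Y^C$-symbol $\phi'$ supported in $\gamma(\supp\phi)$.
\end{lemma}
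\begin{proof}
Elements of $P$ act by changes of variable and phase factors, so the claim for them is standard. For $g\in G$, localize to a ball of radius $Y^{-C}$ and use \eqref{eq:cocycle}. We reduce to $g=w(J)$, with $\phi$ supported near $J$. Up to a scalar, $w(J)$ lies on a one-parameter group fixing $J$. For $\cV_f$, use the path $\cV_{tf}$. In both cases the classical flow stays in $P_{Y^C}$, with polynomially bounded derivatives. Solve the transport equations and apply Duhamel's formula, as in \cite[Theorem 11.1]{Zwo}.
\end{proof}

Suppose that unitary operators $\gamma_i$ satisfy $\gamma_i\Op(\phi_i)\gamma_i^{-1}=\Op(\phi_i\circ\gamma_i^{-1})+O(hY^C)$, and that $c_i\geq0$, $\sum c_i\leq Y$. The $TT^*$ argument gives, for any vectors $x_i$,
\begin{equation}\label{eq:schur}
\Bigl\|\sum c_i\gamma_i\Op(\phi_i)x_i\Bigr\|^2\ll\Bigl(\sup\sum c_i|\phi_i\circ\gamma_i^{-1}|^2+h^{1/2}Y^C\Bigr)\sum c_i\|x_i\|^2 .
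\end{equation}
Cutting into small balls, we obtain \emph{Schur's test}. A sum $\sum\gamma\Op(k_\gamma)$ of at most $Y$ terms, with row sums $\sum|k_\gamma|\leq S_1$ and column sums $\sum|k_\gamma\circ\gamma^{-1}|\leq S_2$, has norm $O(\sqrt{S_1S_2}+1/Y)$.

\section{Two automorphic vectors}\label{sec:vectors}
For $q\in\mathbb N$, let $\Gamma\leq\GL_{n+1}(\cO)$ be the principal congruence subgroup of level $q$. Put $\Gamma_P:=\Gamma\cap P$ and $\Lambda:=\epsilon q\cO^n$. The \emph{symmetries of $b$} are the elements of $\Gamma$. The \emph{symmetries of $a$} are the operators $\gamma_0\cV_f$ with $\gamma_0\in\Gamma_P$ and $f\in\Lambda$. A \emph{shell} is a region of $\Gamma_P\backslash P$ on which $|N_{\K/\mathbb R}\det|^{\pm1}\lessapprox1$.

\begin{proposition}\label{prop:vectors}
There are $\vartheta=\vartheta(n,F)>0$, a level $q\lessapprox1$, vectors $a,b\in\cH$, and positive $\Gamma_P$-invariant measures $\mu_a,\mu_b$ on $P$ with the following properties. Here $x\in\{a,b\}$ and $\phi$ is any $T^\vartheta$-symbol, and $\approx$ denotes equality up to $O(T^{-\vartheta})$.
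\begin{enumerate}[(i)]
\item $\langle\Op(\phi)x,x\rangle\approx\mu_x(\phi)$ and $\|\Op(\phi)x\|^2\approx\mu_x(|\phi|^2)$. Every shell has mass $\lessapprox1$.
\item If $\gamma$ is a symmetry of $x$ to which Lemma \ref{lem:egorov} applies with $Y=T^\vartheta$, then $\Op(\phi)\gamma^{-1}x\approx\Op(\phi)x$ and $\mu_x(\phi\circ\gamma^{-1})\approx\mu_x(\phi)$.
\item There is a $K_0^C$-symbol $0\leq\psi_0\leq1$ with $|\langle\Op(\psi_0)a,b\rangle|\gtrapprox1$.
\item $\mu_a(\mathsf v\phi)\approx0$ for the vector field $\mathsf v$ of any unit element of $\operatorname{Lie}U$.
\end{enumerate}
\end{proposition}

\subsection{The functionals}
We first choose vectors in $\Sigma_{\mathfrak p}$ and $\mathcal S(F_{\mathfrak p}^n)\otimes\Pi_{\mathfrak p}$ at the finite primes. Outside $S$, take the spherical vectors, with Schwartz function $1_{\cO_{\mathfrak p}^n}$. In $S$, take in both spaces the right $\GL_n(\cO_{\mathfrak p})$-invariant Kirillov function supported on $N_n\GL_n(\cO_{\mathfrak p})$. If $\mathfrak p$ divides the different, translate it by a fixed diagonal matrix. These vectors come from the essential vectors of \cite{JPSS} by applying Hecke operators of bounded degree for the next smaller general linear group. They therefore have level $q\le K_0^C$.

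For $W\in C_c^\infty(M)$, let $\Phi_W$ be the resulting element of $\mathcal S(\mathbb A^n;\Pi)$, and set
\[
\varphi_{a,W}(p):=\sum_{u\in F^n}\bigl[(p\Phi_W)(u)\bigr](1)\qquad(p\in P(\mathbb A)).
\]
Let $\varphi_{b,W}\in\Sigma$ be the automorphic form with the corresponding Whittaker function. Both functions are left $P(F)$-invariant. Evaluate them at a finite adelic point, taken from a fixed set of representatives for the class group. This gives functionals $\ell_a,\ell_b$ of $W$. They extend to $\mathcal S(\K^n;\Pi_\infty)$ and to the smooth vectors of $\Sigma_\infty$, respectively, and are invariant under the corresponding symmetries.

Each functional is bounded by $T^{O(1)}$ times a Sobolev norm. For cusp forms, this is Sobolev's lemma. If $\Sigma$ is not cuspidal, Bessel's inequality and Sobolev's lemma give such a bound for its Eisenstein series in mean square over the unitary twists $|\cdot|^{it_j}$ of the constituents. We may therefore replace $\Sigma$ by a twist for which the bound holds, with $|t_j|\le T^{-1}$ and $|t_i-t_j|\geq T^{-2}$. This preserves \eqref{eq:large}. The normalizing $L$-values are then $T^{O(1)}$, and the local Jacquet integrals are unitary up to explicit constants \cite[Appendix A]{FLO}.

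Both $\varphi_{a,W}$ and $\varphi_{b,W}$ are given on $P(\mathbb A)$ by their Whittaker expansions. For the first, expand the cusp forms in its definition. For the second, let $\mathcal D\in\mathcal U(\mathfrak p)$ be the symmetrization of the semi-invariant $\det(v,v\tau,\dots,v\tau^n)$ at one embedding. It acts on $C_c^\infty(M)$ as a nonzero multiple of $\det$, so $W\in\mathcal D\,C_c^\infty(M)$. Its weight shows that $\mathcal D\in\mathfrak n'\mathcal U(\mathfrak g)$ for the nilradical $\mathfrak n'$ of every standard maximal parabolic subgroup. Hence all constant terms of $\varphi_{b,W}$ vanish on $P(\mathbb A)$.

Unfolding, with right Haar measure, now gives
\begin{equation}\label{eq:parseval}
\int_{P(F)\backslash P(\mathbb A)}\varphi_{a,W}\overline{\varphi_{b,W}}\,V(|\det|)
=c_F\sum_r\frac{\lambda(r)}r\int_M|W(g)|^2\,V\Bigl(\frac{N|\det g|}r\Bigr)dg .
\end{equation}
We absorb into $V$ a constant coming from the different. There are analogous formulas for the two norms.

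\subsection{Proof of (i) and (ii)}
Let $\chi$ be a real bump function at $J$, of radius $\rho=T^{-c}$. Write $\mathsf C:=\Op(\chi)^2/\operatorname{tr}\Op(\chi)^2=\sum_k\langle\cdot,W_k\rangle W_k$, and put
\[
m_{xx'}(p):=\sum_k\overline{\ell_x(pW_k)}\,\ell_{x'}(pW_k),\qquad d\mu_x:=m_{xx}\,dp,
\]
with left Haar measure. The bounds for shells follow from the norm formulas and \S\ref{sec:contrary}. By Lemma \ref{lem:egorov}, there is a scalar $\varkappa>0$ with
\[
\int\phi(p)\,p\,\mathsf C\,p^{-1}\,dp=\varkappa^2\bigl(\Op(\phi)+O(\rho Y^C)\bigr)
\]
for all $Y$-symbols $\phi$.

Let $Y_0$ be a small power of $1/\rho$, and let $\phi_0$ be a $Y_0^C$-symbol equal to $1$ on $P_{Y_0}$. Define $x\in\cH$ by $\langle W,x\rangle=\varkappa\,\ell_x(\Op(\phi_0)W)$. Ellipticity and the norm formulas give $\|x\|\le Y_0^C$.

All vectors that occur here have Sobolev norms $T^{O(1)}$, by Lemma \ref{lem:kir}. Interpolation shows that remainders which are $O(h^\infty)$ in $\cH$ are also $O(h^\infty)$ in every Sobolev norm, and so are negligible for $\ell_x$. We may therefore insert or remove $\Op(\phi_0)$ next to any operator microlocalized in $P_{Y_0/2}$. This gives (i), and (ii) follows from the invariance of $\ell_x$.

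\subsection{Proof of (iii)}
We compare $\mu_a$ with a mixture of the measures $|\varphi|^2$, $\varphi\in\Pi$. For $|f|\leq1/2$, let $p_f\in P$ correspond to $\kappa_fJ$. Form $\mathsf C'$ like $\mathsf C$, from a bump function of radius $C\rho$. Lemma \ref{lem:egorov} and ellipticity give
\[
\mathsf C\ll\cV_f^{-1}p_f\,\mathsf C'\,p_f^{-1}\cV_f
\]
up to a negligible operator.

Conjugate this inequality by $p$, pair it with $\ell_a$, and integrate over $(U\cap\Gamma)\backslash U$. This removes the cross terms between different $u$ in the definition of $\varphi_{a,W}$. The argument $u$ is now shifted by $f$. Averaging over $f$ bounds the sum over $u$ by an integral over $\K^n$. The cost is $\lessapprox\mathfrak l(g)$, the number of points of $\cO^ng$ in the unit ball, where $g$ is the image of $pp_f$ in $\GL_n(\K)$.

Consequently, for $U$-invariant $0\le\phi\le1$ supported in a shell,
\begin{equation}\label{eq:dom}
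\mu_a(\phi)\lessapprox\nu(\mathfrak l\,\phi^\sharp)+T^{-1},\qquad\phi^\sharp(p):=\sup_{|f|\le1/2}\phi(p\,p_f^{-1}).
\end{equation}
Here $\nu$ is a mixture of measures $|\varphi(g)|^2dg$, with $\varphi\in\Pi$ of total squared Kirillov norm $\lessapprox1$. It is invariant under scalars. On a shell it has mass $\lessapprox1$, and for measurable $\Omega\subset\K^n$ it satisfies
\begin{equation}\label{eq:siegel}
\int\#\{0\neq u\in\cO^ng\cap\Omega\}\,d\nu(g)\lessapprox\vol\Omega .
\end{equation}
Indeed, Rankin--Selberg unfolding and the coefficient bound of \S\ref{sec:contrary} bound the left side by $K_0^C\int|W_\varphi(g)|^21_\Omega(e_ng)|\det g|\,dg$. This local integral equals $\vol\Omega$ times the squared Kirillov norm. The negligible operator is covered by the same estimate, using Sobolev's lemma in $u$ and $\nu(\mathfrak l)\lessapprox1$.

Suppose that a lattice in the shell has a nonzero vector of length at most $r<1$. Its last successive minimum is $\gtrapprox1$. Hence $\mathfrak l\lessapprox r^{1-nd}\,\#\{u\neq0:|u|\leq r\}$. By \eqref{eq:dom} and \eqref{eq:siegel}, such lattices have $\mu_a$-mass at most $K_0^Cr+T^{-1}$.

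By \eqref{eq:large} and \eqref{eq:parseval}, some component has $|\int V m_{ab}|\geq K_0^{-C}$. We use that component from now on. By Cauchy--Schwarz, we may discard the lattices just considered, with $r=K_0^{-C}$. The remaining ones have representatives in $P_{K_0^C}$. A partition of unity gives (iii).

\subsection{Proof of (iv)}
Let $\phi$ be a $Y$-symbol. Choose small powers $H$ and $1/\varrho$ of $T$, so that $Y$ is a small power of $1/\varrho$, which is a small power of $H$. Periodize $\mathsf v\phi$ under $U\cap\Gamma$ and expand it along $U$. The constant term vanishes. We must bound $\mu_a(\phi_u\,e(\Tr u_0))$, where $u\ne0$ runs over a lattice in $\K^n$, $|u|\le Y^C$, and $\phi_u$ is a $U$-invariant symbol. The remaining terms are smaller than any power of $Y$.

Call a point \emph{resonant} if $|\xi(u)+\zeta(\eta)|\leq H^{-1/2}$ for some $\zeta$ in the dual lattice of $\Lambda$ with $|\zeta|\leq\varrho^{-2}$. This condition is invariant under $\kappa$. The part where $|\xi(u)|\leq H^{-1/4}$ is small by \eqref{eq:siegel}. On the rest, scaling by $t>0$ replaces the expression with $t\xi(u)+t^{-1}\zeta(\eta)$, which is resonant only on a short interval. Thus \eqref{eq:dom} bounds the resonant mass by $H^{-1/4}\varrho^{-C}$.

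At a nonresonant point, there are $t\in\K$ and $f\in\Lambda$ with
\[
|t|\leq H,\qquad|f-t\eta|\leq\varrho,\qquad\Re\,e(\Tr t\xi(u))\leq1/2 .
\]
To see this, take a nonnegative positive definite bump function $\omega$ on $\K^n/\Lambda$, of radius $\varrho$ and mean one. Average over $|t|\leq H$ with a weight of the same kind. The average of $\omega(t\eta)$ is at least $1$. By Fourier expansion, that of $\omega(t\eta)e(\Tr t\xi(u))$ is $o(1)$.

Partition smoothly in the variables $(\eta,\xi)$ at scale $\varrho/H$. These cutoffs are $\kappa$-invariant, and a single $f$ serves each nonresonant piece. There $f_1=t+O(\varrho Y^C)$ and $f_j=O(\varrho Y^C)$ for $j\geq2$. By \eqref{eq:frame}, composition with $\kappa_f$ multiplies $\phi_u\,e(\Tr u_0)$ by the constant $e(-\Tr t\xi(u))$, up to $O(\varrho Y^C)$. Property (ii) now bounds the total nonresonant contribution by $\varrho Y^C$. Decreasing $\vartheta$ completes the proof of Proposition \ref{prop:vectors}.\qed

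\section{Reduction to bounds for long words}\label{sec:reduction}
Fix $\vartheta\gg\theta_1\gg\theta_2\gg\theta_3>0$, each sufficiently small in terms of the previous one. Set
\[
Z:=T^{\theta_1},\qquad\delta:=T^{-\theta_3},\qquad n_0:=\lfloor c/\theta_3\rfloor,\qquad m:=\lfloor n_0^2/2\rfloor .
\]
Implied constants may depend on these choices. \emph{Exponents of $\delta$ denoted by $C$ do not.}

We may assume that $\psi_0$ is supported in a ball $\cC$, of radius $\gtrapprox1$, such that the $\Gamma_P$-translates of $10\cC$ are disjoint. Cut off $a$ and $b$ by a symbol equal to $1$ on $5\cC$ and supported in $10\cC$. Then $\|a\|,\|b\|\lessapprox1$.

\subsection{Return operators}
For a symmetry $\gamma$ of $b$, put $\alpha(\gamma,z):=\log w\in\K[X]/X^{n+1}$, with $w$ as in \eqref{eq:cocycle}. For a symmetry $\gamma=\gamma_0\cV_f$ of $a$, put
\[
\alpha(\gamma,z):=\bigl(\log(1+f_{n-1}X+\dots+f_1X^{n-1})\bmod X^n,\ \log(1-f_n)\bigr).
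\]
These are additive cocycles. The second is so up to $O(T^{-c})$, by \eqref{eq:frame}. We use three kinds of boxes:
\begin{itemize}
\item $\Omega_a$, for $a$: the coefficient of $X^{n-1}$ is at most $K$, and all other entries are at most $1/100$.
\item $\Omega_b$, for $b$: $|\alpha_0|\leq1/100$, and $|\alpha_i|\leq K^i$ for $i\geq1$.
\item $\Omega_j$, for $b$, with $0\le j\le C$: $|\alpha_i|\leq\delta$ for $i<n$, and $|\alpha_n|\leq\delta^{-j/2}$.
\end{itemize}

Let $\mathfrak m(\Omega)$ be the minimum, over $z\in3\cC$, of the number of cosets $\Gamma_P\gamma$ with $\alpha(\gamma,z)\in\Omega/4$. Then $\mathfrak m(\Omega)\gtrapprox\vol\Omega$ for the first two boxes, and $\mathfrak m(\Omega_j)\geq T^{-o(1)}\vol\Omega_j$. For $\Omega_a$, this is the lattice point form of Minkowski's theorem. For the others, note that $v\Gamma$ consists of the unimodular vectors congruent to $v$ modulo $q$. If $u\in q\cO^{n+1}\setminus Fv$ has size at most $Y$, Legendre's sieve gives a positive integer $l\leq Y^{o(1)}$ with $v+lu$ unimodular. Apply Minkowski's theorem to the box shrunk by this factor.

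\begin{lemma}\label{lem:return}
Let $\Omega$ be one of these boxes, for the vector $x$. Let $0\le\Phi\le1$ be smooth, equal to $1$ on $\frac32\Omega$ and supported in $2\Omega$. Let $0\leq\chi\leq1$ be a $\delta^{-C}$-symbol supported in $3\cC$, and let $D\geq1$. Put
\[
\mathfrak n(z):=\sum_\gamma\Phi(\alpha(\gamma,z))\,\chi(\gamma z).
\]
\begin{enumerate}[(a)]
\item $\int_{\mathfrak n\leq D}\chi\,d\mu_x\lessapprox D/\mathfrak m(\Omega)$.
\item Let $0\leq\psi\leq\chi$ be a $\delta^{-C}$-symbol supported where $\mathfrak n\geq D$. Define
\[
k_\gamma(z):=\frac{\psi(z)\,\Phi(\alpha(\gamma,z))\,\chi(\gamma z)}{\mathfrak n(z)},\qquad\mathcal R:=\sum_\gamma\gamma\Op(k_\gamma).
\]
Then $k_\gamma\leq1/D$, the row sums equal $\psi$, and the column sums are $O(\chi)$. Thus $\|\mathcal R\|\ll1$, and $\mathcal R^*x=\Op(\psi)x+O(T^{-\vartheta/2})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\phi\leq\chi$ be a smooth majorant of $\chi1_{\mathfrak n\leq D}$, supported where $\mathfrak n\leq2D$. Invariance and folding give, up to a negligible error,
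\[
\mathfrak m(\Omega)\mu_x(\phi)\leq\int_{\Gamma_P\backslash P}\sum_\gamma\phi(\gamma^{-1}z)\,\Phi(4\alpha(\gamma,\gamma^{-1}z))\,d\mu_x(z).
\]
The integrand is supported in a shell. If $\gamma_1$ contributes to the inner sum, then that sum is at most $\mathfrak n(\gamma_1^{-1}z)\leq2D$. This proves (a).

For the column sum at $z'$, split $2\Omega$ into $O(1)$ pieces whose difference sets lie in $\Omega$. If $\gamma$ belongs to a piece, then $\mathfrak n(\gamma^{-1}z')\geq\sum\chi(\gamma_1^{-1}z')$, the sum being over that piece. Each piece therefore contributes at most $\chi(z')$. The rest follows from Schur's test and Proposition \ref{prop:vectors}(ii).
\end{proof}

\subsection{Three averages}\label{sec:three}
\emph{The operator $\cB$.} Write $z\in P$ as the product of $x\in U=\K^n$ and an element of $\GL_n(\K)$. The coordinate $u_0$ of $u=(\bar u,u')$ is then $\bar u\cdot x+u'$. Discard those $x$ for which some nontrivial character of $\K/q\cO$, of frequency at most $K^{1/10}$, pulls back under $\bar u\mapsto\bar u\cdot x$ to within $K^{-1/2}$ of the dual of $q\cO^n$. By Proposition \ref{prop:vectors}(iv), a smooth cutoff does this at a cost $K^{-1}$ in $\mu_a$-mass. Let $\chi_b$ be that cutoff, multiplied by a bump function equal to $1$ on $\cC$ and supported in $2\cC$.

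Let $\cB$ be the return operator for $\Omega_b$ and $\chi_b$. We take $\psi$ to be $\psi_0\chi_b$, cut off smoothly to $\mathfrak n\geq D$, where $D:=\mathfrak m(\Omega_b)/K_0^C$. By Lemma \ref{lem:return}, $|\langle\cB a,b\rangle|\gtrapprox1$.

At a point of $\supp\chi_b$, consider the scaled coordinates $(w_j/K^j)_j$ of vectors in $v+q\cO^{n+1}$. By the Erd\H os--Tur\'an inequality, a box of side $K^{-c}$ contains $\lessapprox$ its expected number of them. Each vector $v\gamma$ arises from at most one return $\gamma$. The Remez inequality gives:
\begin{equation}\label{eq:remez}
\parbox{0.84\textwidth}{Let $\mathsf Q$ be a real polynomial of fixed degree in the scaled coordinates, with largest coefficient $1$. From any point, the steps of $\cB^*$ with $|\mathsf Q|\leq K^{-1/2}$ have total weight at most $K^{-c}$, where $c$ depends on the degree.}
\end{equation}

\emph{The operator $\cP$.} Let $\chi_2$ be a bump function equal to $1$ on $2\cC$ and supported in $3\cC$. Split it into $\delta^{-C}$ pieces $\chi$ of diameter at most $\delta$. For each piece, let $\mathfrak n_j$ be the count for $\Omega_j$, and put $D_j:=\delta^{-j/4}$. Let $\mathsf s$ be a smooth function increasing from $0$ at $1$ to $1$ at $2$, and set
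\[
\psi_j:=\chi\,\mathsf s(\mathfrak n_j/D_j)\prod_{1\leq i<j}\bigl(1-\mathsf s(\mathfrak n_i/D_i)\bigr).
\]
We have $\mathfrak m(\Omega_j)\geq\delta^{C-j/2}$. By Lemma \ref{lem:return}(a), the functions $\psi_j$ with $1\le j\leq C$, summed over all pieces, equal $\chi_2$ up to $\mu_b$-mass $\delta$. Let $\cP$ be the sum, over the pieces, of the return operators for $(\Omega_j,\chi,\psi_j)$. For a suitable $j$, we have $|\langle\cP\cB a,b\rangle|\gtrapprox1$.

Put $R:=\delta^{-j/2}\le\delta^{-C}$. By \eqref{eq:cocycle}, every step of $\cP$ or $\cP^*$ from a point $\tau$ moves that point by at most $\delta K^C$, and has the form
\begin{equation}\label{eq:return}
\gamma=(1+O(\delta K^C))(1+s\tau^n),\qquad s=\alpha_n,\quad|s|\leq2R .
\end{equation}
On $\supp\psi_j$, we have $\mathfrak n_{j-1}\lessapprox D_{j-1}$ and $\mathfrak n_j\geq D_j$. Hence:
\begin{equation}\label{eq:spread}
\parbox{0.84\textwidth}{From any point, the steps of $\cP^*$ with $s$ in a given ball of radius $R\delta^{1/2}$ have total weight $\lessapprox\delta^{1/4}$.}
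\end{equation}

\emph{The operator $\cA$.} Put $a':=\cP^*\cP\cB a$. Then $\langle\cB^*a',a\rangle=\|\cP\cB a\|^2\gtrapprox1$. Let $\cA$ be the return operator for $\Omega_a$ and $\chi_2$, with $\psi$ equal to $\chi_2$ cut off to $\mathfrak n\geq\mathfrak m(\Omega_a)/K_0^C$. For large $C$, Lemma \ref{lem:return} gives $|\langle\cA\cB^*a',a\rangle|\gtrapprox1$.

Set $\Theta:=\cB\cA^*\cA\cB^*$. Since $\langle\cP\Theta a',\cP\cB a\rangle=\|\cA\cB^*a'\|^2$, we conclude that
\begin{equation}\label{eq:chain}
\|\cP\Theta a'\|\gtrapprox1 .
\end{equation}

\subsection{Localization}\label{sec:loc}
The operators $\Theta$ and $\cB$ are sums of $K^C$ terms, whose amplitudes are $K^C$-symbols. Take a partition $\sum\chi_B^2=1$ on balls of radius $K^{-C_*}$, with $C_*$ large in terms of $m$. Freeze the amplitudes at the center of $B$. This gives weights $c_\iota$ for the terms $\Theta_\iota$ of $\Theta$ that leave $B$, and weights $c_\beta$ for the terms $\beta$ of $\cB$ that enter $B$. Both have total $O(1)$. Put
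\[
x_B:=\Op(\chi_B)\sum c_\beta\,\beta a,\qquad\mu_\beta:=\beta_*\mu_a,\qquad\bar\mu_B:=\sum c_\beta\mu_\beta .
\]

By Schur's test, freezing costs $O(1/K)$, and $\cP$ commutes with $K^{O_m(1)}$-symbols up to $\delta T^{o(1)}$. Thus \eqref{eq:chain} and \eqref{eq:schur} give
\[
\sum_B\sum_\iota c_\iota\|\cP\Theta_\iota\cP^*\cP x_B\|^2\gtrapprox1 .
\]
The row sums of $\cB$ give $\sum_B\bar\mu_B(4B)\lessapprox1$. There is therefore a ball $B_*$ whose term is $\gtrapprox\mathsf M$, where
\[
\mathsf M:=\bar\mu(4B_*)+1/\#\{B\}\geq T^{-o(1)},\qquad\bar\mu:=\bar\mu_{B_*}.
\]

Write $x:=x_{B_*}$, so that $\|x\|^2\ll\mathsf M$. Apply Jensen's inequality to the $m$th power of the positive operator $\sum c_\iota\Theta_\iota^{-1}\cP^*\cP\Theta_\iota$. We find that
\begin{equation}\label{eq:lower}
\|\cW x\|\gtrapprox\mathsf M^{1/2},\qquad\cW:=(\Theta_m^{-1}\cP^*\cP\Theta_m)\cdots(\Theta_1^{-1}\cP^*\cP\Theta_1)\,\cP^*\cP,
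\end{equation}
on average over tuples $(\Theta_1,\dots,\Theta_m)$ with the product weights. We may discard tuples of total weight $K^{-c}$ and then fix one that satisfies \eqref{eq:lower}.

Each $\Theta_i$ has the form $\gamma''\cV_f\gamma'$, where $\gamma''\in\Gamma$ and $\gamma'$ is a step of $\cB^*$. Let $w^{(i)}$ denote the coordinates of $v\gamma'$ at the center of $B_*$. Let $f^{(i)}$ denote those of $f$ at the image of that point, and put $\mathsf p_i:=(w_1^{(i)},w_2^{(i)})/w_0^{(i)}$. We require the following at every archimedean place.
\begin{enumerate}
\item[(G1)] $|f_1^{(i)}|\geq K^{1/2}$, and the coefficient of $X^{n-2}$ in $1/w^{(i)}$ is $\gg K^{n-9/4}$.
\item[(G2)] There are polynomials $L_i$ of degree at most $n_0$, with coefficients $K^{O_m(1)}$, such that $L_i(\mathsf p_j)=\delta_{ij}$.
\end{enumerate}

The first condition in (G1) fails with weight $\lessapprox K^{-1/2}$, because the steps of $\cA^*$ have weight $\lessapprox1/\vol\Omega_a$. The second is covered by \eqref{eq:remez}. For (G2), since $m\leq n_0^2/2$, some normalized polynomial of degree at most $n_0$ vanishes at $\mathsf p_1,\dots,\mathsf p_{i-1}$. By \eqref{eq:remez}, it is rarely small at $\mathsf p_i$. Inverting a triangular matrix gives the $L_i$. For large $C_*$, both conditions persist on $4B_*$, up to constants.

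We also record a property of the measures $\mu_\beta$. By Proposition \ref{prop:vectors}(iv), $\mu_\beta$ is nearly invariant under $\beta U\beta^{-1}$. We call the images under $\beta$ of a fixed basis of $\operatorname{Lie}U$ the \emph{$\beta$-fields}.
\begin{equation}\label{eq:transverse}
\parbox{0.84\textwidth}{For a covector $\theta\ne0$ at a point of $4B_*$, all $\beta$ outside a set of weight $K^{-2c_0}$ have a $\beta$-field $\mathsf v$ with $|\theta(\mathsf v)|\geq K^{-C}|\theta|$. Here $c_0>0$ depends only on $n$ and $F$.}
\end{equation}
Indeed, $\theta([X,\tau])=\Tr(X\Delta)$ for some traceless matrix $\Delta$. If $u=v\beta^{-1}$, the restriction of this form to $\operatorname{Lie}(\beta U\beta^{-1})$ has size $|u\Delta\wedge u|$, up to $K^{\pm C}$. Since $\Delta$ is not scalar, this is a nonzero quadratic expression in $u$, and \eqref{eq:remez} applies.

In view of \eqref{eq:lower}, Theorem \ref{thm:main} reduces to the following.

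\begin{proposition}\label{prop:upper}
$\|\cW x\|^2\ll K^{-c}\,\mathsf M$.
\end{proposition}

\section{Long words}\label{sec:words}
Expand $\cW$ into words $W=\Theta_m^{-1}\gamma_m\Theta_m\cdots\Theta_1^{-1}\gamma_1\Theta_1\gamma_0$. Each $\gamma_i$ is a step of $\cP$ followed by a step of $\cP^*$. Let $s_i$ be the sum of their two parameters in \eqref{eq:return}. Let $k_W(z)$ be the product of the amplitudes along the trajectory of $z$.

\subsection{The classical maps}
For a pair of vectors $\mathbf u=(u,u')$, let $\kappa_{\mathbf u}\tau=\tau+E_{\mathbf u}(\tau)$ be the map \eqref{eq:fiber} formed with $(u,u')$ in place of $(v,f)$. Then $\kappa_{\mathbf u}\circ g=g\circ\kappa_{\mathbf ug}$. Hence $\Theta_i$ acts as $\kappa_{\mathbf u_i}$ followed by an element of $\Gamma$ of size $K^C$, where $\mathbf u_i=(v\gamma',f\gamma')$. We absorb that element into $\gamma_i$ by conjugation, which preserves the shape \eqref{eq:return}. Write $E_i:=E_{\mathbf u_i}$.

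\begin{lemma}\label{lem:words}
Suppose that $k_W(z)\neq0$, with $z\in2B_*$, and put $\tau_i:=\kappa_{\mathbf u_i}(z)$. Then $W=g_W\circ\widetilde W$, where $g_W\in\Gamma$, $\|g_W\|\leq\delta^{-C}$, and
\begin{equation}\label{eq:kick}
\widetilde W(\tau)=\tau-\sum_{i=1}^ms_i\,E_i(\tau)\,\tau_i^n+O(R\delta T^{o(1)}).
\end{equation}
This holds for every $\tau$ within $K^{-C_*}$ of $z$ whose kernel is within $\delta/R^2$ of that of $z$, and also in the complexification. On the ball of radius $\delta^C$ about $z$, the derivatives of $W$ of order $l\ge1$ are $O(\delta^{-Cl})$. The same bound holds for subwords and inverses along the trajectory.
\end{lemma}
\begin{proof}
Write $\delta'$ for any quantity $\delta T^{o(1)}$. Let $\mathsf e$ span the kernel of $z$. Let $U_{\mathsf e}$ be the abelian group of maps $u\mapsto u+\phi(u)\mathsf e$ with $\phi(\mathsf e)=0$. Put $g_i:=\gamma_i\cdots\gamma_0$ and $g_W:=g_m$. Then $\widetilde W$ is the composite of the maps
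\[
\kappa_{\mathbf u_ig_i}^{-1}\circ\kappa_{\mathbf u_ig_{i-1}},
\]
all of which preserve kernels.

We claim that $g_i=(1+O(\delta'))\mathsf n_i$, where $\mathsf n_i\in U_{\mathsf e}$ and $\mathsf n_i-\mathsf n_{i-1}=s_i\tau_i^n+O(R\delta')$. Suppose that $g$ has this shape and that the current point is $\tau'=g\tau''g^{-1}$, where $\tau''$ has kernel $\K\mathsf e$. A further step \eqref{eq:return} replaces $g$ by $(1+O(\delta'))\,g\,(1+s\tau''^n)$. The last factor lies in $U_{\mathsf e}$. Since that group is abelian, $\tau''^n=\tau'^n+O(\delta')$. During the $i$th pair of steps, $\tau'=\tau_i+O(\delta')$. The claim follows.

If $\mathsf e$ moves by $\delta/R^2$, the claim persists for the new line. So let $\tau$ have kernel $\K\mathsf e$, and let $\mathsf n\in U_{\mathsf e}$. By \eqref{eq:fiber}, we have $E_{\mathbf u}(\mathsf n\tau\mathsf n^{-1})=E_{\mathbf u}(\tau)=\mathsf n^{-1}E_{\mathbf u}(\tau)$. Therefore
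\[
\kappa_{\mathbf u\mathsf n}\tau=\tau+E_{\mathbf u}(\tau)\,\mathsf n .
\]
The $i$th pair of maps thus changes the quotient map by $O(\delta')$, and adds $E_i(\tau)(\mathsf n_{i-1}-\mathsf n_i)+O(R\delta')$ to $\tau$. Later terms depend only on the quotient map, so these contributions simply add. This proves \eqref{eq:kick}. Cauchy's estimates give the bounds for derivatives. The proof for subwords and inverses is the same.
\end{proof}

Applying Lemma \ref{lem:egorov} one step at a time, we deduce that
\begin{equation}\label{eq:wordegorov}
W\Op(\phi)W^{-1}=\Op(\phi\circ W^{-1})+O\bigl(h(Y/\delta)^C\bigr)
\end{equation}
for $Y$-symbols $\phi$ supported in that ball.

\subsection{Weights}
Cover $B_*$, with bounded overlap, by balls $B_0$ of radius $r_0:=\delta^{C_2}$. Suppose that $k_W$ does not vanish identically on $B_0$. Let $c_W=c_W(B_0)$ be the product of the numbers $k_\gamma+\delta^{C_1}$ along the trajectory of the center. Each step has at most $\delta^{-C}$ choices. For $C_2\gg C_1\gg1$, Lemma \ref{lem:words} shows that $k_W/c_W$ is bounded and smooth at scale $r_0$, and that
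\begin{equation}\label{eq:weights}
\sum_Wc_W\ll1,\qquad\sum_{B_0,W}c_W1_{W(4B_0)}\ll1 .
\end{equation}
The enlarged weights still satisfy \eqref{eq:spread}. By \eqref{eq:wordegorov}, for a bump function $\chi$ on $B_0$,
\[
\cW\Op(\chi)=\sum_WW\Op(k_W\chi)+O(h\delta^{-C}).
\]

\subsection{Few words agree}
For a ball $B$, put $d_B(W,W'):=\sup_{2B}|W-W'|$.

\begin{lemma}\label{lem:entropy}
For every $W$, the words $W'$ with $d_{B_0}(W,W')\leq h^{1/2}$ have total weight at most $\delta^{m/5-C}$.
\end{lemma}
\begin{proof}
At a cost $\delta^{-C}$, we may fix $g_{W'}$. Let $z$ be the center of $B_0$. For $t\in\K^2$, let $\tau(t)$ be the point at which the coordinate $u_0$ of each vector is replaced by $u_0+t_1u_1+t_2u_2$, the others being unchanged. Since $n\geq3$, all $\tau(t)$ have the same kernel $\K\mathsf e$. We work at one archimedean place at a time.

Define $\phi_i$ by $vE_i(\tau(t))\tau_i^n=\phi_i(t)\mathsf e$. We may set the $\xi_j$ equal to zero here, since the resulting error is absorbed in \eqref{eq:kick}. Put $\lambda_i(t):=1+\mathsf p_i\cdot t$. Coordinates relative to the first vector of $\mathbf u_i$ are obtained by dividing by an element of $\K[X]/X^{n+1}$. Its constant term is $w_0^{(i)}\lambda_i(t)$, and its other terms do not depend on $t$. The coordinates of $v$ therefore have negative degree in $t$, and those of any fixed vector have degree at most zero. By the description following \eqref{eq:frame},
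\[
\phi_i=N_i/\lambda_i^{D_0},\qquad\deg N_i<D_0=O(1).
\]

Up to a factor $K^{\pm C}$, the value $\phi_i(0)$ is the constant coordinate of $v\tau(0)$ at $\tau_i$, taken relative to the first vector of $\mathbf u_i$. By \eqref{eq:frame}, this coordinate equals
\[
-f_1^{(i)}\,[X^{n-2}](1/w^{(i)})+O(K^{n-2}).
\]
Condition (G1) gives $|\phi_i(0)|\geq K^{-C}$.

For a polynomial $\mathsf G=\sum\mathsf G_l$, written in homogeneous parts, define
\[
\mathcal L_{\mathsf G}(\phi):=\sum_l\frac{\mathsf G_l(-\partial)\phi(0)}{l!}.
\]
Then $\mathcal L_{\mathsf G}((\mathsf c+\mathsf p\cdot t)^{-1})=\mathsf c^{-1}\mathsf G(\mathsf p/\mathsf c)$. The derivatives of $(\mathsf c+\mathsf p\cdot t)^{-1}$ of order $D_0-1$ in $(\mathsf c,\mathsf p)$, taken at $(1,\mathsf p_j)$, span the functions $N'/\lambda_j^{D_0}$ with $\deg N'<D_0$. Thus $\mathcal L_{\mathsf G}(\phi_j)$ depends only on the $(D_0-1)$-jet of $\mathsf G$ at $\mathsf p_j$. With $L_i$ as in (G2), take $\mathsf G=(1-(1-L_i)^{D_0})^{D_0}$. We obtain
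\[
\mathcal L_{\mathsf G}\Bigl(\sum_js_j\phi_j\Bigr)=s_i\phi_i(0).
\]

This functional involves derivatives of order $O(n_0)$. Our hypothesis determines those derivatives of $\widetilde W'(\tau(t))$ up to $h^{1/2}\delta^{-Cn_0}$, which is at most $\delta$ by the choice of $n_0$. By Cauchy's estimates, the error in \eqref{eq:kick} contributes $R\delta T^{o(1)}$. Each $s_i$ is therefore confined to a ball of radius $R\delta^{1/2}$. Applying \eqref{eq:spread} $m$ times completes the proof.
\end{proof}

\section{Bounds for long words}\label{sec:bounds}
All balls $B$ in this section have radius $r$ with $T^{-\theta_2}\leq r\leq r_0$. Thus $r^{-C}\leq Z^{0.01}$. By Lemma \ref{lem:words}, each word agrees on $4B_0$, up to $O(h^2)$, with a polynomial map of fixed degree $D_1=O(1/\theta_3)$.

\subsection{Removing concentrated terms}
Take a partition of unity $(\chi_I)$ on balls $I$ of radius $Z^{-1/4}$. Call $\beta$ \emph{light} on $I$ if $\mu_\beta(2I)\leq K^{c_0}\bar\mu(2I)$. The other $\beta$ have total weight at most $K^{-c_0}$. Put
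\[
\psi_\beta:=\sum_{I:\ \beta\text{ light}}\chi_I,\qquad a_\beta:=\Op(\psi_\beta\chi_{B_*})\,\beta a .
\]
By \eqref{eq:schur}, we have $\|x-\sum c_\beta a_\beta\|^2\ll K^{-c_0}\mathsf M$. It therefore suffices to bound $\sum c_\beta\|\cW a_\beta\|^2$.

\subsection{Orthogonality}
\begin{lemma}\label{lem:orth}
Suppose that $hZ^{0.95}\leq d_B(W,W')\leq2hZ$. Let $\phi,\phi'$ be bounded, supported in $B$, and smooth at scale $r$. Then
\[
\sum_\beta c_\beta\,\bigl|\langle W\Op(\phi)a_\beta,W'\Op(\phi')a_\beta\rangle\bigr|\ll K^{-c_0}\bar\mu(2B)+Z^{-1/2}.
\]
\end{lemma}
\begin{proof}
Use canonical coordinates $z_j$ near $B_*$, with Weyl quantizations $\hat z_j$. Write $W'^{-1}W(z)=z+h\Delta(z)$. By Lemma \ref{lem:words} and the polynomial approximation,
\[
|\Delta|+|\nabla\Delta|\ll Z^{1.01},\qquad|\Delta(z)|\geq Z^{-0.01}|W(z)-W'(z)|/h .
\]
Put $\mathsf Y:=\Op(\phi')^*W'^{-1}W\Op(\phi)$. By \eqref{eq:wordegorov},
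\[
[\hat z_j,\mathsf Y]=h\,\mathsf Y\Op(\Delta_j)+O(hZ^{0.01}),
\]
where $\Delta_j$ is cut off near $B$.

Average $\mathsf Y$ over phase space translations, using a bump function of radius $Z^{-2}$. The commutator bound shows that this changes $\mathsf Y$ by $O(Z^{-0.99})$. The average has Weyl symbol $\sigma(z)=\operatorname{tr}(\mathsf YO_z)$, where $O_z$ is the quantized bump function at $z$, normalized to have trace one. Its trace norm is $O(1)$. Hence $\sigma$ is bounded and smooth at scale $Z^{-2}$. The commutator identity gives
\[
d\sigma=i\sigma\theta+O(Z^{0.01}),
\]
where the covector $\theta$ is symplectically dual to $\Delta$. The inner product in the lemma is $\int\sigma\psi_\beta^2\chi_{B_*}^2\,d\mu_\beta+O(Z^{-1/2})$. We split this integral over the balls $I$ on which $\beta$ is light.

Suppose first that $|\theta|\geq Z^{0.89}$ at the center of $I$, and apply \eqref{eq:transverse} there. The exceptional $\beta$ contribute $O(K^{-c_0}\bar\mu(2I))$, because they are light. For each other $\beta$, some $\beta$-field satisfies $\mathsf v\sigma=i\theta_0\sigma+O(Z^{0.8})$ on $I$, with $\theta_0$ constant and $|\theta_0|\geq Z^{0.88}$. Integration by parts, using Proposition \ref{prop:vectors}(iv), bounds its contribution by $Z^{-0.05}\mu_\beta(2I)+T^{-\vartheta/2}$.

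It remains to bound the mass of the other balls $I$. Rescale $B$ to unit size. Let $\mathsf Q$ be the largest real component of the polynomial approximating $W-W'$, normalized to have supremum $1$ on $2B$. On the remaining balls, $|\mathsf Q|\ll t_0:=Z^{-0.05}$. At every point, some derivative of $\mathsf Q$ of order at most $D_1$ is $\gg1$. Put $t_l:=t_0^{3^{-l}}$, and consider the least $l\ge1$ for which some derivative of order $l$ exceeds $t_l$ at the center of $I$. This gives a derivative $\mathsf Q_1$ of order $l-1$ with
\[
|\mathsf Q_1|\ll t_l^3,\qquad|\nabla\mathsf Q_1|\gg t_l\qquad\text{on }I .
\]

Apply \eqref{eq:transverse} to $d\mathsf Q_1$, and treat the exceptional $\beta$ as before. For the others, $I$ lies in one of $O(1)$ sets
\[
\{|\mathsf Q_1|\ll t_l^3,\ |\mathsf v\mathsf Q_1|\geq t_lK^{-C}\},\qquad\mathsf v\text{ a $\beta$-field}.
\]
A segment of an orbit of $\mathsf v$ of length $t_lK^{-C'}$ meets such a set in length $O(t_l^2K^C)$. Averaging a smooth majorant along $\mathsf v$ shows that the set has $\mu_\beta$-mass $\ll t_lK^{O(1)}\mu_\beta(2B)+T^{-\vartheta/2}$. Since $t_l$ is a fixed negative power of $T$, this suffices.
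\end{proof}

\subsection{Finding a good scale}
Fix $\eps>0$ with $D_1\eps\leq\theta_1/100$. Put $r_j:=r_0T^{-j\eps}$ for $0\leq j\leq L$, where $L$ is maximal with $r_L\geq T^{-\theta_2}$. Over each $B_0$, take partitions of unity $(\chi_B)$ on balls of radius $r_j$. Define
\[
\omega_B(W):=\sum_{d_B(W,W')\leq hZ}c_{W'},\qquad\omega_B'(W):=\sum_{d_B(W,W')\leq hZ^{0.95}}c_{W'} .
\]
Call $(B,W)$ \emph{good} if $\omega_B'(W)\leq T^{-\eps}\omega_B(W)$. Let $\mathsf g_{j,W}$ be the sum of the $\chi_B$ over the good balls of radius $r_j$. Decompose each amplitude $k_W$ according to
\begin{equation}\label{eq:stop}
1=\sum_{j=1}^L\mathsf g_{j,W}\prod_{1\le i<j}(1-\mathsf g_{i,W})+\prod_{j=1}^L(1-\mathsf g_{j,W}).
\end{equation}

\begin{lemma}\label{lem:good}
The last term of \eqref{eq:stop} contributes $O(T^{-1})$ to $\cW$ on $B_*$.
\end{lemma}
\begin{proof}
Suppose that this term is nonzero at $z$. Then there are balls $B_j\ni z$, of radii $r_j$, none of which is good for $W$. The growth of polynomials of degree $D_1$ gives $\omega'_{B_j}(W)\leq\omega_{B_{j-1}}(W)$. By Lemma \ref{lem:entropy},
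\[
\omega_{B_L}(W)\leq T^{L\eps}\omega_{B_0}(W)\leq T\delta^{m/5-C}.
\]

On $2B_L$, the words agree up to $h^2$ with polynomial maps of degree $O(1/\theta_2)$. They thus fall into at most $T^{C_3}$ classes of diameter at most $hZ$, where $C_3$ depends on $\theta_2$ \emph{but not on $\theta_3$}. For a given $B_L$, the words in question have total weight at most $T^{C_3+1}\delta^{m/5-C}$. Since $m\asymp\theta_3^{-2}$ and $\delta=T^{-\theta_3}$, this is at most $T^{-2}$ when $\theta_3$ is small. Now sum over the balls $B_L$.
\end{proof}

\subsection{Conclusion}
Let $\cW_j$ be the contribution of the $j$th term of \eqref{eq:stop}. It is the sum, over good pairs $(B,W)$ of radius $r_j$, of $c_WW\Op(\phi_{B,W})$, where $\phi_{B,W}$ is as in Lemma \ref{lem:orth}. Insert the identity $1=\omega_B(W)^{-1}\sum_{d_B(W,W_0)\leq hZ}c_{W_0}$. This gives
\[
\cW_j=\sum_{B,W_0}c_{W_0}\,\mathcal F_{B,W_0},\qquad
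\mathcal F_{B,W_0}:=\sum_{\substack{(B,W)\text{ good}\\d_B(W,W_0)\leq hZ}}\frac{c_W}{\omega_B(W)}\,W\Op(\phi_{B,W}).
\]
The range of $\mathcal F_{B,W_0}$ is microlocalized in $W_0(2B)$. By \eqref{eq:schur} and \eqref{eq:weights},
\[
\|\cW_ja_\beta\|^2\ll\sum_{B,W_0}c_{W_0}\|\mathcal F_{B,W_0}a_\beta\|^2+Z^{-1}.
\]

The coefficients $c_W/\omega_B(W)$ in $\mathcal F_{B,W_0}$ have sum $O(1)$. Indeed, a ball of radius $hZ$ in a space of polynomial maps of fixed degree is covered by $O(1)$ sets of diameter $hZ/2$.

Expand the square and sum over $\beta$ with the weights $c_\beta$. Each pair $(W,W')$ contributes $O(\bar\mu(2B)+Z^{-1/2})$ trivially. By symmetry and goodness, the pairs with $d_B(W,W')\leq hZ^{0.95}$ have total coefficient at most
\[
\sum_W\frac{c_W}{\omega_B(W)}\cdot\frac{\omega_B'(W)}{\omega_B(W)}\ll T^{-\eps}.
\]
Lemma \ref{lem:orth} applies to all other pairs. There are at most $Z^{0.01}$ balls, and they have bounded overlap. We obtain
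\[
\sum_\beta c_\beta\|\cW_ja_\beta\|^2\ll K^{-c_0}\bar\mu(4B_*)+Z^{-1/4}\ll K^{-c_0}\mathsf M .
\]
Since $L=O(1)$, this estimate and Lemma \ref{lem:good} prove Proposition \ref{prop:upper}. That contradicts \eqref{eq:lower}, and Theorem \ref{thm:main} follows.\qed

\end{document}
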